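\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\vep}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\nS}{\nabla_\Sigma}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Mean curvature flow with strong irreversibility]{Non-fattening and uniqueness of arrival times for mean curvature flow with strong irreversibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The positive mean curvature flow $V=H_+$ describes a set which may shrink but never grow. Its arrival time solves the level set mean curvature equation with zero Dirichlet data in the viscosity sense. The convergence of the exit time game of Kohn and Serfaty rests on uniqueness for this problem, which has been known for mean convex and for star-shaped domains. We prove a comparison principle on every bounded Lipschitz domain in every dimension. Consequently, the flow of such a domain never fattens, the arrival time is locally Lipschitz and depends on the domain in a Lipschitz way, and the game converges. The proof trades the irreversibility constraint for an obstacle and estimates a one-parameter family of traveling waves of the penalized obstacle problem.
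\end{abstract}

\maketitle

\section{Introduction}\label{S:I}

The mean curvature flow is the $L^2$ gradient flow of the perimeter. The level set method of Evans and Spruck~\cite{ES} and of Chen, Giga and Goto~\cite{CGG} continues it past singularities. However, the evolving level set may develop an interior. This \emph{fattening} expresses a loss of uniqueness, and it can occur for smooth initial hypersurfaces~\cite{IW}. It does not occur for mean convex or star-shaped ones (see~\cite{ES,BSS} and also~\cite{HW}). In this work we study the \emph{strongly irreversible} version of the flow, in which a bounded set $\Omega\subset\R^n$, $n\ge2$, moves with inward normal velocity
\begin{equation}\label{pmcf}
V=H_+:=\max\{H,0\}.
\end{equation}
Here the mean curvature $H$ is positive for balls. Mean concave parts of the boundary wait until the motion reaches them. There is no avoidance between moving and waiting parts. Thus a front may run into the original boundary from inside, even when $\Omega$ is a smooth Jordan domain in the plane.

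Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$. The level set formulation of \eqref{pmcf} is
\begin{equation}\label{ls}
\partial_t w+\big(F(\nabla w,D^2w)\big)_+=0\ \mbox{ in }\R^n\times(0,\infty),\qquad w|_{t=0}=w_0:=\max\{d,-1\},
\end{equation}
where $F(p,X):=-\operatorname{tr}X+Xp\cdot p/|p|^2$. For the Allen--Cahn equation, Akagi and Efendiev~\cite{AE} found that such a positive part can be replaced by an obstacle, namely the initial datum itself. Akagi, Kuehn and Nakamura~\cite{AKN} used this reformulation to construct a one-parameter family of traveling waves and to prove convergence to them. The corresponding form of \eqref{ls} is
$$
\max\{\partial_tw+F(\nabla w,D^2w),\ w-w_0\}=0,
$$
that is, mean curvature flow constrained to stay in $\overline\Omega$. For curvature flows this link appears in Almeida, Chambolle and Novaga~\cite{ACN}. Its advantage is that the constraint now acts only on $\partial\Omega$. Hence the time $u(x)$ at which the front leaves $x$ solves
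\begin{equation}\label{D}
F(\nabla u,D^2u)=1\ \mbox{ in }\Omega,\qquad u=0\ \mbox{ on }\partial\Omega,
\end{equation}
with the boundary condition understood in the viscosity sense (Definition~\ref{D:sol}). This condition need not be attained. For the annulus $\{1<|x|<2\}$, for instance, the solution is $(4-|x|^2)/(2n-2)$.

For strictly mean convex $\Omega$, problem \eqref{D} has a unique Lipschitz solution~\cite{ES}. Kohn and Serfaty~\cite{KS} met \eqref{D} on nonconvex domains as the limit problem of a two-person game. In an appendix to their paper, Barles and Da Lio proved a comparison result for star-shaped domains, and the general case was left open. Liu~\cite{Liu} tied the question to fattening for \eqref{pmcf} and showed that comparison can fail for domains of figure-eight type. To our knowledge, the question has remained open for general smooth domains, even in the plane.

Our main result answers it for all domains whose boundary is locally a Lipschitz graph.

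\begin{theorem}[Comparison principle]\label{T:CP}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain. If $u$ is a subsolution and $v$ is a supersolution of \eqref{D}, then
$$
u\le v\quad\mbox{in }\Omega .
$$
Moreover, there is a locally Lipschitz function $\tau:\Omega\to(0,\infty)$ which is the restriction to $\Omega$ both of a subsolution and of a supersolution. In particular, $u\le\tau\le v$ in $\Omega$.
\end{theorem}

The annulus shows that the inequality does not extend to $\partial\Omega$. For the flow itself we obtain the following contrast with the unconstrained case.

\begin{theorem}[Non-fattening]\label{T:NF}
Let $\Omega$ be as in Theorem~\ref{T:CP} and let $w$ solve \eqref{ls}. Then, for every $t\ge0$,
$$
\{w(\cdot,t)>0\}=\{x\in\Omega:\tau(x)>t\},\qquad \{w(\cdot,t)=0\}\cap\Omega=\{\tau=t\},
$$
and $\{w(\cdot,t)=0\}$ has empty interior.
\end{theorem}

Both theorems follow from a quantitative estimate, in which the perturbed sets need no regularity.

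\begin{theorem}[Lipschitz dependence on the domain]\label{T:stab}
Let $\Omega$ be as in Theorem~\ref{T:CP} and let $E\subset\Omega$ be compact. There are $C_E,\varrho_E>0$ with the following property. Let $0<\varrho\le\varrho_E$, and let $\Omega',\Omega''$ be open sets which contain $\{d>\varrho\}$ and are contained in $\{d>-\varrho\}$. If $u$ is a subsolution of \eqref{D} on $\Omega'$ and $v$ is a supersolution of \eqref{D} on $\Omega''$, then
$$
u\le v+C_E\varrho\quad\mbox{on }E .
$$
\end{theorem}

We next recall the game of~\cite{KS} in a planar domain. At each step Paul chooses a unit vector $e$, Carol chooses a sign, and Paul moves by $\pm\sqrt2\,\vep e$. Let $\tau_\vep(x)$ be $\vep^2$ times the least number of steps in which Paul, starting from $x$, can force his exit from $\Omega$.

\begin{corollary}[Convergence of the Kohn--Serfaty game]\label{C:game}
If $\Omega\subset\R^2$ is a bounded Lipschitz domain, then $\tau_\vep\to\tau$ locally uniformly in $\Omega$ as $\vep\to0$.
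\end{corollary}

The assumption on the boundary cannot simply be dropped. The following variant of the figure-eight examples will be checked in \S\ref{Ss:ex}.

\begin{proposition}[Failure at a non-Lipschitz point]\label{P:ex}
For $\Omega=(0,1)^2\cup(-1,0)^2$ there are a subsolution $u$ and a supersolution $v$ of \eqref{D} such that $u>v$ on a nonempty open subset of $\Omega$.
\end{proposition}

In the mean convex case the front has a positive minimal speed, so a shift in time absorbs a perturbation of the domain. In the star-shaped case a dilation does so. Neither is available here, and the danger is a front which stalls, either inside $\Omega$ or as it runs into $\partial\Omega$. The first possibility is excluded by the next estimate, whose point is that the bound does not depend on $\vep$.

\begin{theorem}[Interior gradient estimate]\label{T:grad}
Let $0<\vep\le R$. Let $u\in C^\infty(B_R)$ satisfy $0\le u\le T$ and
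$$
-\Div\frac{\nabla u}{W}=\frac1W,\qquad W:=\sqrt{\vep^2+|\nabla u|^2}.
$$
Then $W(0)\le R\exp\big(C_n(1+T/R^2)^2\big)$, where $C_n$ depends only on $n$.
\end{theorem}

The second possibility is excluded by a comparison function which combines the speed with a vector field transversal to $\partial\Omega$ and with a correction that is strongly convex across $\partial\Omega$.

\begin{remark}[Origin of the tools]
The idea of studying an irreversible flow through its obstacle formulation is taken from~\cite{AKN}, where a family of traveling waves also appears. The waves used here are the translating graphs of elliptic regularization~\cite{ES,Il}. Penalization of obstacles in mean curvature flow appears in~\cite{MN,RS}. The proof of Theorem~\ref{T:grad} follows the plan of Bombieri, De Giorgi and Miranda~\cite{BDM} and Trudinger~\cite{Tr} for minimal graphs, with Huisken's formula~\cite{Hu} in place of the mean value inequality. Combinations of the speed with the normal component of a dilation field are used in~\cite{BSS,Sm}, and exponential test functions in gradient bounds in~\cite{Ko}.
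\end{remark}

\noindent{\bf Structure of the paper.}
Section~\ref{S:ob} relates \eqref{ls} to \eqref{D}. Section~\ref{S:tw} constructs the traveling waves. Section~\ref{S:OL} divides the proof of Theorem~\ref{T:stab} into four phases and derives the main results. The estimates needed there are proved in Sections~\ref{S:int} and~\ref{S:bd}. Two standard viscosity arguments are given in the appendices.

\smallskip
\noindent{\bf Notation.}
We write $X:Y=\operatorname{tr}(XY)$ for symmetric matrices and $|X|$ for the operator norm. We fix $R_0$ with $\{d\ge-2\}\subset B_{R_0}$ and set $T:=R_0^2/(2n-2)$, except in Theorem~\ref{T:grad} and its proof. Unless indicated otherwise, constants depend only on $\Omega$.

\section{Arrival times via an obstacle problem}\label{S:ob}

\subsection{Viscosity solutions}

Set $\mathcal N(p):=\{p/|p|\}$ for $p\ne0$ and $\mathcal N(0):=\overline{B_1}$. A function $u$ satisfies the \emph{subsolution inequality} at $x$ if, whenever $\varphi\in C^2$ and $u-\varphi$ has a local maximum at $x$ relative to the domain of $u$,
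$$
-(I-\eta\otimes\eta):D^2\varphi(x)\le1\quad\mbox{for some }\eta\in\mathcal N(\nabla\varphi(x)).
$$
The \emph{supersolution inequality} is defined with local minima and with $\ge1$. This is the convention of~\cite{ES}. The inequalities defined by the semicontinuous envelopes of $F$ imply these.

\begin{definition}[Sub- and supersolutions]\label{D:sol}
Let $\Omega$ be a bounded open set. A \emph{subsolution} of \eqref{D} is an upper semicontinuous $u:\overline\Omega\to\R$ which satisfies the subsolution inequality at all points of $\Omega$ and at all $x\in\partial\Omega$ with $u(x)>0$. A \emph{supersolution} is a lower semicontinuous $v:\overline\Omega\to\R$ which satisfies the supersolution inequality at all points of $\Omega$ and at all $x\in\partial\Omega$ with $v(x)<0$.
\end{definition}

Testing with a constant at a minimum point shows that every supersolution is nonnegative. The next lemma covers the cases in which the boundary causes no difficulty. It is proved in Appendix~\ref{A:cp}.

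\begin{lemma}[Comparison with barriers]\label{L:cp}
Let $\Omega'$ be a bounded open set, and let $u$ and $v$ be a sub- and a supersolution of \eqref{D} on $\Omega'$.
\begin{enumerate}
\item[(i)] If $U\ge0$ is continuous and satisfies the supersolution inequality in an open neighbourhood of $\overline{\Omega'}$, then $u\le U$.
\item[(ii)] If $U\in C(\overline{\Omega'})$ satisfies the subsolution inequality in $\Omega'$ and $U\le0$ on $\partial\Omega'$, then $U\le v$.
\end{enumerate}
\end{lemma}

\subsection{From the irreversible flow to the Dirichlet problem}

Equation \eqref{ls} is geometric and degenerate parabolic. We use the following facts from the level set theory~\cite{CGG,BSS,Giga}. Problem \eqref{ls} has a unique bounded, uniformly continuous viscosity solution $w$, and the comparison principle holds. Moreover, the characteristic functions $\chi_{\{w\ge0\}}$ and $\chi_{\{w>0\}}$ are a sub- and a supersolution of the equation, respectively.

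Since $F_+\ge0$, the initial datum is a stationary supersolution. Hence $w\le w_0$, and by comparison with time shifts $w$ is nonincreasing in $t$. Comparison with a shrinking sphere gives $\{w\ge0\}\subset\overline\Omega\times[0,T]$. For $x\in\overline\Omega$ we may therefore define
$$
u^+(x):=\max\{t\ge0:w(x,t)\ge0\},\qquad u^-(x):=\min\{t\ge0:w(x,t)\le0\}.
$$
These functions are upper and lower semicontinuous, respectively, and $0<u^-\le u^+$ in $\Omega$. The following lemma is the form of the obstacle reformulation that we need.

\begin{lemma}\label{L:arr}
The function $u^+$ is a subsolution and $u^-$ is a supersolution of \eqref{D}.
\end{lemma}

\begin{proof}
Let $\varphi$ touch $u^+$ from above at $x_0\in\overline\Omega$, with $t_0:=u^+(x_0)>0$. Near $(x_0,t_0)$ the set $\{w\ge0\}$ lies in $\{t\le\varphi(x)\}$. Hence $\chi_{\{w\ge0\}}-(\varphi-t)$ has a local maximum there, relative to the whole space. This gives $-1+(F_*)_+\le0$, where $F_*$ is the lower envelope of $F$ at $(\nabla\varphi,D^2\varphi)(x_0)$. Thus $F_*\le1$.

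Similarly, let $\varphi$ touch $u^-$ from below at $x_0\in\Omega$. Then $\chi_{\{w>0\}}-(\varphi-t)$ has a local minimum at $(x_0,u^-(x_0))$. Hence $(F^*)_+\ge1$ for the upper envelope, and so $F^*\ge1$. There is no condition on $\partial\Omega$, since $u^-\ge0$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:ex}}\label{Ss:ex}

Put $c=(\frac12,\frac12)$. Define $v:=\frac14-\frac12|x\mp c|^2$ on the square $\pm[0,1]^2$. This is a continuous supersolution with $v(0)=0$. Next put $\psi_\pm:=\frac18-\frac12|x\mp c|^2$ and $\psi:=\max\{0,\psi_+,\psi_-\}$, and define
$$
u(x):=\sup_{\lambda\ge1}\psi(\lambda x)\ \mbox{ for }x\ne0,\qquad u(0):=\tfrac18 .
$$
This function is upper semicontinuous, and it is continuous away from the origin.

If $u(x)=\psi(x)>0$, a test function for $u$ at $x$ is also one for the solution $\psi_+$ or $\psi_-$. At every other point $x$ to be tested, $u\ge u(x)$ on a segment in $\overline\Omega$ having $x$ in its relative interior. If $e$ is the direction of this segment, a test function satisfies $\nabla\varphi\cdot e=0$ and $D^2\varphi\, e\cdot e\ge0$. So the subsolution inequality holds with a unit vector $\eta\perp e$. Finally, $u(\lambda c)=\frac18>v(\lambda c)$ for small $\lambda>0$. \qed

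\section{Traveling waves for the penalized problem}\label{S:tw}

From now on $\Omega$ is a bounded Lipschitz domain.

\subsection{A transversal vector field}

Let $d_\sigma$ be the mollification of $d$ by a standard kernel supported in $B_\sigma$. Then
\begin{equation}\label{moll}
|d_\sigma-d|\le\sigma,\qquad|\nabla d_\sigma|\le1,\qquad|D^2d_\sigma|\le C_n/\sigma .
\end{equation}

\begin{lemma}\label{L:xi}
There are $\xi\in C_c^\infty(\R^n;\R^n)$ with $|\xi|\le1$, and constants $\kappa\in(0,\frac18]$ and $r_0\in(0,1)$, such that
\begin{equation}\label{xi}
\xi\cdot\nabla d_\sigma\ge8\kappa\quad\mbox{on }\{|d|\le r_0\}\ \mbox{ for all }0<\sigma\le r_0 .
\end{equation}
\end{lemma}

\begin{proof}
Near each boundary point, $\Omega$ is the epigraph of a Lipschitz function in some direction $e$. Locally, $\Omega$ is then stable under adding vectors of $B_{ct}(te)$, for some $c>0$ and all small $t>0$, and its complement is stable under subtracting them. Hence $d(x+te)\ge d(x)+ct$, so that $e\cdot\nabla d\ge c$ a.e.\ near that point. A partition of unity yields a field $\xi$ with $\xi\cdot\nabla d\ge c'>0$ a.e.\ near $\partial\Omega$. Mollification changes this bound by at most $\sigma\sup|D\xi|$.
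\end{proof}

\subsection{The profile equation and its linearization}

Fix a smooth convex function $\beta$ with $\beta=0$ on $(-\infty,0]$ and $\beta>0$ on $(0,\infty)$. For $0<r\le r_0/2$, $|s|\le r/2$ and $K>0$, put
$$
\rho:=d_{r/8},\qquad D:=\{\rho>-r\},\qquad k:=K\beta(s-\rho),\qquad m:=K\beta'(s-\rho).
$$
By \eqref{xi}, $D$ is a smooth bounded open set. The force $k$ penalizes the obstacle, which is placed at $\{\rho=s\}$. Since $\beta(z)\le z\beta'(z)$, we have in $D$
\begin{equation}\label{km}
\partial_sk=m\ge0,\qquad\nabla k=-m\nabla\rho,\qquad0\le k\le2rm,\qquad m\,\xi\cdot\nabla\rho\ge8\kappa m .
\end{equation}
We consider the profile equation
\begin{equation}\label{P}
-\Div\nu+k=V\ \mbox{ in }D,\qquad u=0\ \mbox{ on }\partial D,
\end{equation}
where
$$
W:=\sqrt{\vep^2+|\nabla u|^2},\qquad V:=\frac1W,\qquad\nu:=\frac{\nabla u}W,\qquad a:=I-\nu\otimes\nu .
$$
Equivalently, $Q[u]:=-a:D^2u+kW=1$.

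The graph $\Sigma$ of $u/\vep$ has unit normal $N=(\nu,-\vep V)$ and mean curvature vector $HN$ with $H=-\Div\nu$. Equation \eqref{P} says that $\Sigma$, translated with velocity $Y:=-e_{n+1}/\vep$, is a traveling wave with normal speed $V=Y\cdot N=H+k$.

We identify functions on $D$ with functions on $\Sigma$, and denote by $A$ the second fundamental form. Then
$$
\nS f\cdot\nS g=a\nabla f\cdot\nabla g,\qquad
\Delta_\Sigma f=V\Div(Wa\nabla f)=a:D^2f+H\,\nu\cdot\nabla f .
$$
Define
\begin{gather*}
\Box f:=-a:D^2f+k\,\nu\cdot\nabla f=V\nu\cdot\nabla f-\Delta_\Sigma f,\\
q:=|A|^2+\nu\cdot\nabla k,\qquad\cL f:=\Box f-qf .
\end{gather*}
Note that $\Box f\ge0$ at an interior maximum of $f$, and that
\begin{equation}\label{rules}
\Box(fg)=f\Box g+g\Box f-2\nS f\cdot\nS g,\qquad
\Box\log f=\frac{\cL f}f+q+|\nS\log f|^2 .
\end{equation}

\begin{lemma}[Basic identities]\label{L:id}
Let $u$ be a smooth solution of the equation in \eqref{P}, where $k$ is any smooth function. Then
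\begin{gather}
\cL V=0,\qquad\cL\nu_i=-\partial_ik,\label{id1}\\
\Box u=1-\vep^2kV,\qquad|\nS u|\le\vep,\label{id2}\\
\cL(Vz)=V^2\nu\cdot\nabla z-\Div(Va\nabla z)\quad\mbox{for every smooth }z.\label{id3}
\end{gather}
The right-hand side of \eqref{id3} is the linearization of $-\Div\nu-V$ with respect to $u$, in the direction $z$.
\end{lemma}

\begin{proof}
The tangential part $Y^\top$ of $Y$ has horizontal component $-V\nu$. Hence $\Box=-\Delta_\Sigma-\nabla_{Y^\top}$. By the symmetry of $A$ we have $\nabla_{Y^\top}N=\nS V$, and by the Codazzi equations $\Delta_\Sigma N=-|A|^2N-\nS H$. Therefore
$$
\Box N=|A|^2N-\nS k=qN-(\nabla k,0),
$$
and the components of this identity are \eqref{id1}. The relations \eqref{id2} follow from $Q[u]=1$, $\nu\cdot\nabla u=W-\vep^2V$ and $a\nabla u\cdot\nabla u=\vep^2|\nu|^2$. Finally,
$$
\cL(Vz)=V\Box z-2a\nabla V\cdot\nabla z,\qquad\Div(Va\nabla z)=V\Delta_\Sigma z+2a\nabla V\cdot\nabla z,
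$$
which gives \eqref{id3}.
\end{proof}

\subsection{Construction of the waves}

\begin{lemma}[Existence]\label{L:exist}
For each $r\le r_0/2$ there are $K(r)$, $C(r)$ and $\vep(r)\in(0,r]$ such that the following holds for $K=K(r)$, $0<\vep\le\vep(r)$ and $|s|\le r/2$. Problem \eqref{P} has a unique solution $u=u_s\in C^\infty(\overline D)$, which depends smoothly on $s$, and
\begin{equation}\label{apriori}
0\le u\le T,\qquad W\le C(r),\qquad\Box u\ge\tfrac12 .
\end{equation}
Moreover, $u_{r/2}\le r$ on $\overline D\cap\{\rho\le r/4\}$.
\end{lemma}

\begin{proof}
We first choose $K$. Let $-r<b\le s-r/8$, and let $\Theta$ be smooth on $[-r,b]$ with $\Theta'>0$, $\Theta(-r)=0$ and $\Theta(b)=T$. On the strip $\{-r\le\rho\le b\}$ we have $|\nabla\rho|\ge8\kappa$, and therefore
$$
Q[\Theta(\rho)]\ge8\kappa K\beta(r/8)\min\Theta'-C(\Theta,r)\ge1
$$
if $K$ is large, independently of $\vep$. We fix $K$ so that this holds for two barriers. The first has $b=-5r/8$ and is used for all $s$. The second has $b=3r/8$ and $\Theta(r/4)\le r$, and is used for $s=r/2$. We then require $\vep\max k\le\frac12$.

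We apply the continuity method, replacing $k$ by $k_\theta:=\theta k+(1-\theta)/\vep$ for $0\le\theta\le1$. Note that $k\le k_\theta\le1/\vep$. For $\theta=0$ the solution is $u=0$. The linearization has no term of order zero, so it is invertible, and the classical comparison principle holds.

For every $\theta$, the function $0$ is a subsolution and $(R_0^2-|x|^2)/(2n-2)$ is a supersolution. Hence $0\le u\le T$. Then $u\le\Theta(\rho)$ in the strips above. The first barrier bounds $|\nabla u|$ on $\partial D$, and the second gives the last assertion.

Let $\mu>2\max|\nabla k|$. At points where $W\ge2\vep$, \eqref{id2} gives $\Box u\ge\frac12$. At such points, by \eqref{rules} and \eqref{id1},
$$
\Box(\log W-\mu u)=-q-|\nS\log V|^2-\mu\Box u\le|\nabla k|-\mu/2<0 .
$$
Thus $We^{-\mu u}$ attains its maximum on $\partial D$ or at a point where $W<2\vep$. Hence $W\le C(r)$.

For fixed $\vep$, the H\"older gradient estimate and the Schauder estimates~\cite[Chapters 13 and 6]{GT} complete the continuity method. Smooth dependence on $s$ follows from the implicit function theorem. For $\theta=1$ we have $\Box u\ge1-\vep k\ge\frac12$ everywhere.
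\end{proof}

\section{Stability of arrival times -- Outline --}\label{S:OL}

In what follows, $K=K(r)$ and $u=u_s$ is given by Lemma~\ref{L:exist}. Each statement holds for all sufficiently small $r$, all $|s|\le r/2$, and all $\vep$ below a threshold which may depend on $r$. \emph{The constants in the estimates do not depend on $r$, $s$ or $\vep$.}

\subsection{Initial phase}

The first estimate says that the front does not stall inside $\Omega$.

\begin{lemma}[Speed in the interior]\label{L:ph1}
For each $\delta>0$ there is $C_\delta$ such that $W\le C_\delta$ on $\{d\ge\delta\}$, provided that $r\le\delta/2$.
\end{lemma}

\begin{proof}
If $d(x)\ge\delta$, then $\rho\ge r/2$, and so $k=0$, on $B_{\delta/2}(x)$. Apply Theorem~\ref{T:grad}, which is proved in Section~\ref{S:int}.
\end{proof}

\subsection{Second phase}

Near $\partial\Omega$ the front may be slow, but only where it is directed into $\Omega$.

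\begin{lemma}[Speed near the boundary]\label{L:ph2}
There are a constant $\Lambda\ge1$ and a smooth function $h$ with $2\kappa\le h\le3\kappa$, both depending only on $\Omega$, such that
$$
\xi\cdot\nu-h+\Lambda V\ge0\quad\mbox{in }\overline D .
$$
\end{lemma}

\subsection{Third phase}

The positive function $\xi\cdot\nu-h+\kappa+\Lambda V$ controls the response of the wave to a displacement of the obstacle.

\begin{lemma}[Dependence on the obstacle]\label{L:ph3}
There is a constant $C$ such that
$$
-\partial_su_s\le C(1+W)\quad\mbox{in }\overline D .
$$
\end{lemma}

Lemmas~\ref{L:ph2} and~\ref{L:ph3} are proved in Section~\ref{S:bd}.

\subsection{Final phase}

Fix a small $r$. By \eqref{apriori}, along a sequence $\vep\to0$ we have
$$
u_{-r/2}\to U_r^+,\qquad u_{r/2}\to U_r^-\qquad\mbox{uniformly on }\overline D .
$$
At a point where $\varphi$ touches $u_s$ from above, $-a:D^2\varphi\le1-kW\le1$. At a point where $\varphi$ touches $u_s$ from below and $k=0$, we have $-a:D^2\varphi\ge1$. In both cases $\nu=\nabla\varphi/\sqrt{\vep^2+|\nabla\varphi|^2}$ there. The usual passage to the limit at strict extrema therefore shows the following.
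\begin{enumerate}
\item[(a)] $U_r^+\ge0$ satisfies the supersolution inequality in $\{\rho>-r/2\}$.
\item[(b)] $U_r^-$ satisfies the subsolution inequality in $D$, and $U_r^-\le r$ where $\rho\le r/4$.
\end{enumerate}
Let $E\subset\Omega$ be compact. We integrate the estimate of Lemma~\ref{L:ph3} over $|s|\le r/2$ and use Lemma~\ref{L:ph1}. For small $r$ this gives
\begin{equation}\label{gap}
U_r^+-U_r^-\le C_E'r\quad\mbox{on }E .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:stab}]
Take $r=8\varrho$. By \eqref{moll}, the closures of $\Omega'$ and $\Omega''$ lie in $\{\rho\ge-r/4\}$, and $\partial\Omega''\subset\{\rho\le r/4\}$. By (a), (b) and Lemma~\ref{L:cp},
\begin{equation}\label{sandwich}
u\le U_r^+\ \mbox{ on }\overline{\Omega'},\qquad U_r^--r\le v\ \mbox{ on }\overline{\Omega''}.
\end{equation}
For small $\varrho$ both sets contain $E$. Then \eqref{gap} gives $u\le v+8(C_E'+1)\varrho$ on $E$.
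\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:CP} and~\ref{T:NF}]
Take $\Omega'=\Omega''=\Omega$ in Theorem~\ref{T:stab} and let $\varrho\to0$. This gives $u\le v$ in $\Omega$. By Lemma~\ref{L:arr}, it follows that $u^+=u^-=:\tau$ in $\Omega$.

By \eqref{sandwich} we have $U_r^--r\le\tau\le U_r^+$. By \eqref{gap}, $\tau$ is thus the locally uniform limit of $U_r^+$ as $r\to0$. Lemma~\ref{L:ph1} shows that $\tau$ is locally Lipschitz.

The two identities in Theorem~\ref{T:NF} follow from the definition of $u^\pm$, the monotonicity of $w$ in time, and $w\le w_0$. If $\{w(\cdot,t)=0\}\subset\overline\Omega$ had an interior point, then $\tau$ would be constant on a ball in $\Omega$. This contradicts the supersolution inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:game}]
The upper and lower half-relaxed limits $\overline\tau\ge\underline\tau$ of $\tau_\vep$ are a sub- and a supersolution of \eqref{D} (see~\cite{KS} and Appendix~\ref{A:game}). Theorem~\ref{T:CP} gives $\overline\tau=\underline\tau=\tau$ in $\Omega$, which is the locally uniform convergence.
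\end{proof}

\section{Interior gradient estimate}\label{S:int}

In this section we prove Theorem~\ref{T:grad}, and $C$ depends only on $n$. Replacing $u$ by $u(R\,\cdot)/R^2$ and $\vep$ by $\vep/R$, we may assume $R=1$. The graphs
$$
\Sigma_t:=\{(x,(u(x)-t)/\vep):x\in B_1\},\qquad t\in\R,
$$
form a smooth mean curvature flow with $H=1/W>0$. Let $\cB_\varrho$ be the ball of radius $\varrho$ about the origin of $\R^{n+1}$. The origin lies on $\Sigma_{t_0}$, where $t_0:=u(0)\le T$. Since $u\ge0$ and $\vep\le1$,
\begin{equation}\label{empty}
\Sigma_t\cap\cB_1=\emptyset\quad\mbox{for }t\le-1 .
\end{equation}

Below, $\partial_t$ denotes the normal time derivative for functions on $\Sigma_t$, and $\bar\nabla$ is the gradient in $\R^{n+1}$. We shall estimate
$$
\ell:=\log(1+W)=J(H),\qquad J(z):=\log(1+1/z).
$$
We have $(\partial_t-\Delta_\Sigma)H=|A|^2H$, $J'<0$ and $J''\ge(J')^2$. Hence
\begin{equation}\label{ell}
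(\partial_t-\Delta_\Sigma)\ell\le-|\nS\ell|^2,\qquad0\le H\ell\le1 .
\end{equation}

\subsection{Area bound}

Test the equation by $(u-T)\eta$, where $\eta\in C_c^\infty(B_1)$ satisfies $0\le\eta\le1$ and $\eta=1$ on $B_{3/4}$. This gives
$$
\int\eta\,\frac{|\nabla u|^2}W\le T\int|\nabla\eta| .
$$
Since $W\le|\nabla u|^2/W+1$, we get $\int_{B_{3/4}}W\le C(1+T)$. The area element of $\Sigma_t$ is $(W/\vep)\,dx$, and the point above $x$ stays in $\cB_{3/4}$ for a time at most $2\vep$. Therefore
\begin{equation}\label{area}
\int_\R\mathcal H^n(\Sigma_t\cap\cB_{3/4})\,dt\le C(1+T).
\end{equation}

\subsection{Integral bound}

Now let $\eta\in C_c^\infty(\cB_{3/4})$ satisfy $0\le\eta\le1$ and $\eta=1$ on $\cB_{1/2}$. By \eqref{ell} and an integration by parts,
\begin{align*}
\frac d{dt}\int_{\Sigma_t}\ell\eta^2
&=\int_{\Sigma_t}\big(\eta^2\partial_t\ell+2\eta\,H\ell\,N\cdot\bar\nabla\eta-H^2\ell\eta^2\big)\\
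&\le\int_{\Sigma_t}\big(-2\eta\nS\eta\cdot\nS\ell-\eta^2|\nS\ell|^2+2|\bar\nabla\eta|\big)
\le C\,\mathcal H^n(\Sigma_t\cap\cB_{3/4}).
\end{align*}
The function $\ell$ has disappeared from the right-hand side. By \eqref{empty} and \eqref{area},
\begin{equation}\label{L1}
\int_{\Sigma_t\cap\cB_{1/2}}\ell\le C(1+T)\quad\mbox{for all }t .
\end{equation}

\subsection{Pointwise bound}

For $t<t_0$ and $X\in\R^{n+1}$ put
$$
\Gamma(X,t):=(4\pi(t_0-t))^{-n/2}e^{-|X|^2/(4(t_0-t))}.
$$
Let $\zeta\in C_c^\infty(\cB_{1/2})$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $\cB_{1/4}$. For a function $\psi(X,t)$ write
$$
\mathcal P\psi:=\psi_t+\Div_\Sigma\bar\nabla\psi+2HN\cdot\bar\nabla\psi-H^2\psi .
$$
Since $\ell$ is a subsolution of the heat equation on $\Sigma_t$,
$$
\frac d{dt}\int_{\Sigma_t}\ell\,\zeta\Gamma\le\int_{\Sigma_t}\ell\,\mathcal P(\zeta\Gamma).
$$
Huisken's identity~\cite{Hu} reads $\mathcal P\Gamma=-\Gamma\,(H-N\cdot\bar\nabla\log\Gamma)^2\le0$. Moreover, $\Gamma$ and $\bar\nabla\Gamma$ are bounded on the support of $\bar\nabla\zeta$. Hence
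$$
\mathcal P(\zeta\Gamma)\le\Gamma\Div_\Sigma\bar\nabla\zeta+2\nS\zeta\cdot\nS\Gamma+2\Gamma HN\cdot\bar\nabla\zeta\le C(1+H)\chi_{\cB_{1/2}} .
$$
We integrate over $(-1,t_0)$. As $t\uparrow t_0$, the integral $\int_{\Sigma_t}\ell\zeta\Gamma$ tends to $\log(1+W(0))$. By \eqref{empty}, the bound $H\ell\le1$, \eqref{area} and \eqref{L1},
$$
\log(1+W(0))\le C\int_{-1}^{t_0}\int_{\Sigma_t\cap\cB_{1/2}}(\ell+1)\,dt\le C(1+T)^2 .
$$
This proves Theorem~\ref{T:grad}. \qed

\section{Estimates up to the boundary}\label{S:bd}

\subsection{A comparison function}

We start with the correction term $h$. It is convex on average along every hyperplane which nearly contains $\xi$.

\begin{lemma}\label{L:h}
For every $M>0$ there are $\delta\in(0,r_0]$ and $h\in C^\infty(\R^n)$, constant outside a compact set, such that $2\kappa\le h\le3\kappa$ and
\begin{equation}\label{hconv}
(I-\eta\otimes\eta):D^2h(x)\ge M\quad\mbox{if }\ |d(x)|\le\delta,\ \ |\eta|\le1,\ \ |\xi(x)\cdot\eta|\le4\kappa .
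\end{equation}
\end{lemma}

\begin{proof}
Let $x$ and $\eta$ be as in \eqref{hconv} and put $p:=\nabla d_\delta(x)$. By \eqref{xi}, we have $\xi\cdot(p-(\eta\cdot p)\eta)\ge4\kappa$. Hence
$$
(I-\eta\otimes\eta)p\cdot p\ge|p-(\eta\cdot p)\eta|^2\ge16\kappa^2 .
$$
Choose $b>0$ with $16\kappa^2b^2-nC_nb\ge1$, where $C_n$ is the constant in \eqref{moll}. Take $\vartheta\in C_c^\infty(\R;[0,1])$ with $\vartheta(z)=e^{b(z-3)}$ on $[-2,2]$, and put
$$
h:=2\kappa+\kappa\,\vartheta(d_\delta/\delta).
$$
Since $|d_\delta(x)|\le2\delta$, we obtain
$$
(I-\eta\otimes\eta):D^2h\ge\kappa\,\vartheta\,\delta^{-2}(16\kappa^2b^2-nC_nb)\ge\kappa e^{-5b}\delta^{-2}.
$$
It remains to take $\delta$ small.
\end{proof}

By \eqref{rules}, \eqref{id1}, \eqref{km} and $\sum_i|\nS\nu_i|^2\le|A|^2$,
\begin{align*}
\cL(\xi\cdot\nu)&=m\,\xi\cdot\nabla\rho+\sum_i\big(\nu_i\Box\xi_i-2\nS\xi_i\cdot\nS\nu_i\big)\\
&\ge8\kappa m-C_\xi(1+k+|A|),
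\end{align*}
where $C_\xi$ depends only on $n$ and $\|\xi\|_{C^2}$. We now fix $\delta$ and $h$ by applying Lemma~\ref{L:h} with
$$
M:=C_\xi+\frac{C_\xi^2}{2\kappa}+2 .
$$
Thus $\delta$ and $h$ depend only on $\Omega$. We restrict $r$ by
$$
r\le\delta/2,\qquad2r(C_\xi+\sup|\nabla h|)\le\kappa .
$$
Since $|\nu\cdot\nabla k|\le m$, we have
\begin{align*}
\cL(-h)&=a:D^2h-k\,\nu\cdot\nabla h+qh\\
&\ge a:D^2h-k|\nabla h|+2\kappa|A|^2-3\kappa m .
\end{align*}
We add the last two estimates, and use $k\le2rm$ and $C_\xi|A|\le\frac\kappa2|A|^2+C_\xi^2/(2\kappa)$. The function $g:=\xi\cdot\nu-h$ then satisfies
\begin{equation}\label{Lg}
\cL g\ge\tfrac32\kappa|A|^2+4\kappa m+a:D^2h-M+2\quad\mbox{in }D .
\end{equation}
We put $C_1:=M+n\sup|D^2h|$.

\subsection{Proof of Lemma~\ref{L:ph2}}

Let $f:=-g\le2$ and $\mu:=C_1/\kappa$. Suppose that $fWe^{-\mu u}$ has a positive maximum over $\overline D$, attained at $x_0$. Otherwise there is nothing to prove. Since $f(x_0)>0$, we have $\xi\cdot\nu<3\kappa$ at $x_0$.

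We claim that $x_0\in\partial D$ or $d(x_0)\ge\delta$. Suppose not. Then $x_0\in D$ and $|d(x_0)|\le\delta$. At $x_0$ we have $\nS\log V=\nS\log f-\mu\nS u$. Hence, by \eqref{rules}, \eqref{id1}, \eqref{id2} and \eqref{apriori},
\begin{align*}
0&\le\Box(\log f-\log V-\mu u)
=\frac{\cL f}f+|\nS\log f|^2-|\nS\log V|^2-\mu\Box u\\
&\le\frac{\cL f+2\mu\vep|\nS f|}f-\frac\mu2 .
\end{align*}
As $|\nS f|\le|A|+C$, we have $2\mu\vep|\nS f|\le\kappa|A|^2+1$ for small $\vep$. With \eqref{Lg} this gives
\begin{equation}\label{alt}
\tfrac12\mu f\le M-1-a:D^2h\quad\mbox{at }x_0 .
\end{equation}
If $\xi\cdot\nu\ge-4\kappa$, then the right-hand side of \eqref{alt} is negative by \eqref{hconv}, which is impossible. If $\xi\cdot\nu<-4\kappa$, then $f\ge6\kappa$. So the left-hand side is at least $3C_1$, while the right-hand side is less than $C_1$. This proves the claim.

If $d(x_0)\ge\delta$, then $W(x_0)\le C_\delta$ by Lemma~\ref{L:ph1}. If $x_0\in\partial D$, then $\nu$ is a nonnegative multiple of $\nabla\rho$ there, so $\xi\cdot\nu\ge8\kappa|\nu|$. Hence $|\nu|<\frac38$ and $W(x_0)=\vep(1-|\nu|^2)^{-1/2}\le2$. In both cases
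$$
fW\le\Lambda:=2e^{\mu T}\max\{2,C_\delta\}\quad\mbox{in }\overline D,
$$
which is the assertion. \qed

\subsection{Proof of Lemma~\ref{L:ph3}}

Put $G:=g+\kappa+\Lambda V$. By Lemma~\ref{L:ph2},
$$
\kappa\le G\le1+\Lambda V\le1+\Lambda/\vep .
$$
Since $\cL V=0$ and $q\le|A|^2+m$, estimate \eqref{Lg} gives
\begin{equation}\label{LG}
\cL G=\cL g-\kappa q\ge\tfrac12\kappa|A|^2+3\kappa m-C_1 .
\end{equation}
Next put $\phi:=-V\partial_su$. Differentiating \eqref{P} in $s$ and using \eqref{id3} and \eqref{km}, we find
$$
\cL\phi=m\ \mbox{ in }D,\qquad\phi=0\ \mbox{ on }\partial D .
$$

We compare $\phi$ with a power of $G$ slightly below one, in order to absorb a gradient term. Set
$$
\gamma:=1-\vep^{3/2},\qquad\lambda:=\frac{2C_1}\kappa+4 .
$$
We take $\vep$ so small that
\begin{equation}\label{small}
\gamma\ge\tfrac12,\qquad(1-\gamma)G\le\tfrac\kappa4,\qquad G^{1-\gamma}\le2,\qquad\lambda^2\sqrt\vep\le1 .
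\end{equation}
Suppose that $Z:=\phi\,G^{-\gamma}e^{-\lambda u}$ has a positive maximum. It is attained at some $x_0\in D$. There $\nS\log\phi=\gamma\nS\log G+\lambda\nS u$. By convexity of the square and \eqref{id2},
$$
|\nS\log\phi|^2\le\gamma|\nS\log G|^2+\frac{\lambda^2\vep^2}{1-\gamma}\le\gamma|\nS\log G|^2+1 .
$$
Hence \eqref{rules} and \eqref{apriori} give, at $x_0$,
$$
0\le\Box\log Z\le(1-\gamma)q+\frac m\phi-\gamma\frac{\cL G}G+1-\frac\lambda2 .
$$
By \eqref{LG} and \eqref{small},
$$
(1-\gamma)q\le\frac{\kappa(|A|^2+m)}{4G},\qquad
\gamma\frac{\cL G}G\ge\frac{\kappa|A|^2+6\kappa m}{4G}-\frac{C_1}\kappa .
$$
It follows that
$$
0\le m\Big(\frac1\phi-\frac\kappa G\Big)+\frac{C_1}\kappa+1-\frac\lambda2=m\Big(\frac1\phi-\frac\kappa G\Big)-1 .
$$
Since $m\ge0$, this forces $\phi<G/\kappa$ at $x_0$. Thus $\max Z\le G(x_0)^{1-\gamma}/\kappa\le2/\kappa$. This bound holds trivially if $Z\le0$. Therefore
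$$
\phi\le\frac2\kappa e^{\lambda T}G^\gamma\le\frac2\kappa e^{\lambda T}(1+\Lambda V)\quad\mbox{in }\overline D .
$$
Multiplying by $W$, we obtain $-\partial_su\le\frac2\kappa e^{\lambda T}(W+\Lambda)$. \qed

\appendix

\section{Proof of Lemma~\ref{L:cp}}\label{A:cp}

(i) Suppose that $\max(u-(1+\theta)U)>0$ for some $\theta>0$. Let $S$ be a compact neighbourhood of $\overline{\Omega'}$ inside the open set where $U$ satisfies the supersolution inequality. Let $(x_j,y_j)$ maximize
$$
u(x)-(1+\theta)U(y)-j|x-y|^4\quad\mbox{over }\overline{\Omega'}\times S .
$$
Then $u(x_j)>0$ and $x_j-y_j\to0$. So $y_j$ is interior to $S$ for large $j$.

If $x_j=y_j$, then $U$ is touched from below at $y_j$ by a function whose first and second derivatives vanish there. This is impossible. Hence $p:=4j|x_j-y_j|^2(x_j-y_j)\ne0$. By the theorem on sums~\cite[Theorem 3.2]{CIL}, there are matrices $X\le X'$ such that $(p,X)$ is a limiting superjet of $u$ at $x_j$ relative to $\overline{\Omega'}$, and $(p,X')$ is a limiting subjet of $(1+\theta)U$ at $y_j$. As $u(x_j)>0$, the subsolution inequality applies even if $x_j\in\partial\Omega'$. We obtain the contradiction
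$$
1+\theta\le F(p,X')\le F(p,X)\le1 .
$$
Letting $\theta\to0$ proves (i).

(ii) Suppose that $\max(U-(1+\theta)v)>0$, and maximize $U(x)-(1+\theta)v(y)-j|x-y|^4$ over $\overline{\Omega'}\times\overline{\Omega'}$. Since $v\ge0$, the values $U(x_j)$ are bounded below by a positive constant. So $x_j$ stays away from $\partial\Omega'$, and so does $y_j$ for large $j$. The rest of the argument is the same. \qed

\section{Limits of the game}\label{A:game}

We recall the argument of~\cite{KS} to show that it needs no regularity of $\partial\Omega$. We have $\tau_\vep=0$ outside $\Omega$, and
$$
\tau_\vep(x)=\vep^2+\min_{|e|=1}\max_\pm\tau_\vep(x\pm\sqrt2\,\vep e)\quad\mbox{for }x\in\Omega .
$$
The choice $e\perp x$ increases $|x|^2$ by $2\vep^2$. Hence $0\le\tau_\vep\le T+\vep^2$.

Let $\overline\tau-\varphi$ have a strict local maximum at $x_0$ relative to $\overline\Omega$, where $x_0\in\Omega$ or $\overline\tau(x_0)>0$. This is also a local maximum relative to $\R^2$, because $\overline\tau=0$ outside $\overline\Omega$. Along a subsequence there are points $x_\vep\in\Omega$, $x_\vep\to x_0$, which maximize $\tau_\vep-\varphi$ near $x_0$ up to an error $\vep^3$. Thus, for every unit vector $e$,
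$$
0\le\vep^2+\sqrt2\,\vep|\nabla\varphi(x_\vep)\cdot e|+\vep^2D^2\varphi(x_\vep)e\cdot e+o(\vep^2).
$$
We choose $e\perp\nabla\varphi(x_\vep)$ and pass to the limit. This gives $-D^2\varphi(x_0)e\cdot e\le1$ for some unit vector $e\perp\nabla\varphi(x_0)$, which is the subsolution inequality in the plane.

At a strict local minimum $x_0\in\Omega$ of $\underline\tau-\varphi$, the reverse of the displayed inequality holds for Paul's optimal choice $e=e_\vep$. Any limit $e$ of $e_\vep$ then satisfies $e\perp\nabla\varphi(x_0)$ and $-D^2\varphi(x_0)e\cdot e\ge1$. Since $\underline\tau\ge0$, there is no condition on $\partial\Omega$. \qed

\end{document}
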